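\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\fs}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}\newcommand{\bg}{\mathbf g}\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
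\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\avg}{avg}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The error term in the Eskin--Mozes--Shah theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the variety of $n\times n$ matrices with a fixed irreducible characteristic polynomial in $\Z[x]$, where $n\ge3$, and let $d=n(n-1)/2$. Eskin, Mozes and Shah proved that $X$ has asymptotically $\fc T^d$ integral points of norm at most $T$. We show that the error is $O(T^{d-\delta})$, with $\delta>0$ independent of $n$. For smooth weights supported on regular matrices, the count agrees with the corresponding sum of orbital integrals up to $O(T^{d-cn})$.

As an application, we count the integral points in a dilated generic box of regular matrices with error $O(T^{d-1+C/n})$. This is optimal apart from the term $C/n$.
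\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\chi\in\Z[x]$ be monic and irreducible of degree $n\ge3$, and let $X$ be the scheme of $n\times n$ matrices with characteristic polynomial $\chi$. Put
\[
d=\tfrac{n(n-1)}2,\qquad G=\{g\in\mathrm{GL}_n(\R)\mid\det g=\pm1\},\qquad\Gamma=\mathrm{GL}_n(\Z).
\]
The group $G$ acts transitively on $X(\R)$ by $g\cdot A=gAg^{-1}$. Let $m$ be the invariant probability measure on $[G]=G/\Gamma$. For a bounded Borel function $f$ of compact support on $M_n(\R)$, set
\[
N(f)=\sum_{A\in X(\Z)}f(A),\qquad J(f)=\int_{[G]}\sum_{A\in X(\Z)}f(g\cdot A)\,dm(g).
\]
Given a norm on $M_n(\R)$, let $N(X,T)$ be the number of $A\in X(\Z)$ with $\|A\|\le T$.

The quantity $J(f)$ is the contribution of the trivial representation to $N(f)$. When $X\subset\mathrm{SL}_n$, it is the sum of $\kappa$-orbital integrals studied by Lee \cite[Theorem 1.1 and Appendix B]{Lee}. Our subject is the size of $N(f)-J(f)$.

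\subsection{Backgrounds}
\subsubsection{\textbf{The main term}}
Building on \cite{DRS,EM}, Eskin, Mozes and Shah \cite{EMS} proved that $N(X,T)\sim\fc T^d$. The relation between such formulas and products of local densities was worked out in \cite{BR,WX}. Jeon and Lee \cite{JL} evaluated the constant by orbital integrals for a large class of $\chi$, and Lee \cite{Lee} identified the main term with a part of the geometric side of Arthur's trace formula. These results give no rate of convergence.

\subsubsection{\textbf{The error term}}
For $n=2$ the variety is symmetric, and a power saving follows from mixing \cite{BO}. For $n\ge3$ it is not even spherical, and the proof in \cite{EMS} rests on Ratner's measure classification. The circle method does not apply either, since the number $n^2$ of variables is less than twice the sum of the degrees of the equations.

Sarkar \cite{Sar} obtained an error $O(T^{3-\kappa})$, for some $\kappa>0$, when $n=3$ and $\chi$ splits over $\R$. He used the effective equidistribution theorem in rank two of \cite{LMWY}. We know of no published error term for $n\ge4$. Upper bounds that are uniform in $\chi$ are studied in \cite{BGS,Hab}.

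\subsection{Main Result}
Throughout, $c$ and $C$ denote positive \emph{absolute} constants. Implied constants may depend on $n$, $\chi$ and the other fixed data.

\subsubsection{\textbf{A saving independent of $n$}}
\begin{theorem}\label{thm:ball}
There is an absolute constant $\delta>0$ such that, for every $n\ge3$, every $\chi$ and every norm,
\[
N(X,T)=\fc\,T^d+O(T^{d-\delta}).
\]
\end{theorem}
For the supremum norm, $N(X,T)$ is constant between consecutive integers, which forces $\delta\le1$. So only the numerical value of $\delta$ can be improved.

\subsubsection{\textbf{A saving that grows with $n$}}
A matrix is \emph{regular} if it has a cyclic vector. A function depending on $T$ is \emph{$R$-smooth} if its derivatives of each order $k\ge0$ are $O_k(R^k)$.

\begin{theorem}\label{thm:smooth}
There are absolute constants $c,\theta>0$ with the following property. If $w$ is $T^\theta$-smooth and is supported in a fixed compact set of regular matrices, then $f(A)=w(A/T)$ satisfies
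\[
N(f)=J(f)+O(T^{d-cn}).
\]
\end{theorem}
Thus, for large $n$, the orbital integrals also give many lower order terms.

\begin{corollary}\label{cor:exp}
For a fixed smooth $w$ of compact support in the regular matrices, there are constants $\fc_j(w)$ such that
\[
\sum_{A\in X(\Z)}w(A/T)=\sum_{0\le j<cn}\fc_j(w)\,T^{d-j}+O(T^{d-cn}).
\]
\end{corollary}

\subsubsection{\textbf{Sketch of proof}}
As in \cite{EMS}, we study translates of a compact torus orbit in $[G]$. A typical translate is close to an orbit of the centralizer of a regular nilpotent element, as in \cite{Sar}. We show that it has full entropy down to the scale $T^{-1/2}$, and then use the decay of matrix coefficients.

Combining dimension growth with a spectral gap is the plan of \cite{LMW,LMWY}, and the spectral step goes back to \cite{Ven}. Slicing a box into layers and applying the Brascamp--Lieb inequality to each layer follows B\'enard--He \cite{BH1,BH2} and Lin \cite{Lin}. Averaging entropy over scales comes from \cite{HS}.

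The large savings come from a large deviation form of the entropy estimate. It holds for \emph{every} subset of the orbit of measure at least $T^{-cn}$, and the entropy lost is only the logarithm of the reciprocal of that measure. The algebraic reason is Lemma \ref{lem:alg}: the relevant stability condition survives the removal of any torus directions of total degree less than $cn^2$. We use no closing lemma and no sum-product estimate.

\subsection{Application}
Let $\cQ=\{A\mid\ell_i(A)\le b_i\text{ for all }i\}$ be a compact polytope in $M_n(\R)$, where the $\ell_i$ are integral linear forms and $b_i\in\R$. We call $\cQ$ \emph{transversal} if, at each nilpotent $A\in\cQ$, the differentials of the $n$ coefficients of the characteristic polynomial and the forms $\ell_i$ with $\ell_i(A)=b_i$ are linearly independent. By Sard's theorem, almost every coordinate box consisting of regular matrices is transversal.

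\begin{theorem}\label{thm:box}
There is an absolute constant $C$ such that, for every transversal $\cQ$,
\[
|X(\Z)\cap T\cQ|=\fc_\cQ\,T^d+O(T^{d-1+C/n}).
\]
If $\cQ$ contains a nilpotent matrix, then $\fc_\cQ>0$ and the error is not $o(T^{d-1})$.
\end{theorem}

The proof counts matrices with an entry in an interval of length $T^{C/n}$. This cannot follow from equidistribution in small balls. There are about $T^d$ points on a variety of dimension $2d$, so most balls of radius $T^{1/2-\eps}$ are empty. We pass this barrier by transferring entropy to a torus bundle over $[G]$.

\begin{remark}
The constants $c$ and $1/C$ are small, so Theorems \ref{thm:smooth} and \ref{thm:box} are of interest for large $n$. We do not prove them for norm balls, which contain nilpotent matrices that are not regular. We do not track the dependence on $\chi$.
\end{remark}

\textbf{Organization.} Section \ref{sec:orbits} reduces the count to torus orbits. Section \ref{sec:linear} proves a linear entropy inequality, which Section \ref{sec:flat} applies to these orbits. The main results are proved in Section \ref{sec:main}, and the application in Section \ref{sec:app}. Two computations are deferred to Appendix \ref{app}.

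\subsection{Notations}
\begin{itemize}
\item Logarithms are to base $2$, $t=\lceil\log T\rceil$ is large, and $\be(x)=\exp(2\pi ix)$.
\item $\fg=\mathfrak{sl}_n(\R)$, $|\cdot|$ is the Euclidean norm, and $A^\circ$ is the traceless part of $A$.
\item $e=\sum_iE_{i,i+1}$, $h=\mathrm{diag}(\frac{n-1}2,\dots,\frac{1-n}2)$, $a_r=2^{rh}$, and $\fu=\langle e,e^2,\dots,e^{n-1}\rangle$.
\item $\square=[0,1)^{n-1}$, and $2^r*\omega=(2^{jr}\omega_j)_j$ for $\omega\in\R^{n-1}$. A \emph{cell of level $r$} is a set $2^{-r}*(k+\square)$ with $k\in\Z^{n-1}$. Its volume is $2^{-dr}$.
\item $H$ is Shannon entropy, $H_{\rm diff}$ is differential entropy, and $I$ is mutual information. For a random vector $Z$, we write $Z_x$ for the dyadic cube of side $2^{-x}$ containing it, and $H_x(Z)=H(Z_x)$.
\end{itemize}

\section{Torus orbits and measures}\label{sec:orbits}
\subsection{Orbits}
The set $X(\Z)$ is a finite union of $\Gamma$-orbits. Fix a representative $A_0$ of one of them, with centralizer $G_{A_0}$. By Dirichlet's unit theorem, $G_{A_0}\Gamma/\Gamma$ is compact. Let $\mu$ be its invariant probability measure, and put $\mu_B=g\mu$ for $B=g\cdot A_0$.

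Normalize Haar measure on $G$ compatibly with $m$, and fix $\psi\in C_c^\infty(G)$ of integral $1$. For $B\in X(\R)$, define
\[
\Phi_B(g\Gamma)=\sum_{\gamma\in\Gamma}\psi(g\gamma)f\big((g\gamma)^{-1}\cdot B\big).
\]
By unfolding, the integral of $\Phi_{g\cdot A_0}(g\Gamma)$ over $G/(\Gamma\cap G_{A_0})$ is the sum of $f$ over $\Gamma\cdot A_0$. Write $J(f)=\int f\,dm_X$, so that $m_X$ is an invariant measure on $X(\R)$. Integrating first along $G_{A_0}$, we find that $N(f)-J(f)$ is a fixed convex combination, over the representatives $A_0$, of
\begin{equation}\label{eq:unfold}
\int_{X(\R)}\big(\mu_B(\Phi_B)-m(\Phi_B)\big)\,dm_X(B).
\end{equation}
Omitting $m(\Phi_B)$ gives $N(f)$ itself.

\subsection{Measures}
\begin{lemma}\label{lem:vol}
We have $m_X\{\|B\|\le T\}=\fc T^d+O(T^{d-1})$ with $\fc>0$. For $0<\delta<1$, the set of $B$ with $|B|\ll T$ and $|(B^\circ/T)^{n-1}|\ll T^{-\delta}$ has measure $O(T^{d-\delta}\log^nT)$.
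\end{lemma}
\begin{proof}
The orbit $X(\R)$ contains a block diagonal matrix whose blocks are scalars or elliptic of size $2$. A block with eigenvalues $x\pm ib$ is $\mathrm O(2)$-conjugate to $\left(\begin{smallmatrix}x&y\\-b^2/y&x\end{smallmatrix}\right)$ with $|y|\ge b$. The invariant measure is $(1-b^2/y^2)\,dy$, which is Lebesgue measure in a variable $y+O(1)$. By the Iwasawa decomposition, $m_X$ is therefore a multiple of the image of $dk\,dY$ under a map $(k,Y)\mapsto k\cdot(Y+O(1))$, where $k\in\mathrm O(n)$ and $Y$ is strictly upper triangular. Both assertions follow, since the $(1,n)$ entry of $Y^{n-1}$ is $\prod_iY_{i,i+1}$.
\end{proof}

By invariance, $m_X$ is also a multiple of the Leray measure on a fibre of the characteristic polynomial map. This map is a submersion exactly at the regular matrices. Replacing $A$ by $A/T$ divides its $j$-th coefficient by $T^j$. Hence, for $w$ as in Corollary \ref{cor:exp}, $T^{-d}J(w(\cdot/T))$ is a smooth function of $1/T$ near $0$. So the corollary follows from Theorem \ref{thm:smooth} and Taylor's formula.

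\subsection{Paths}
For each nilpotent orbit, fix an $\mathfrak{sl}_2$-triple $(e',2h',f')$ with $e'$ in Jordan form and $h'$ diagonal. For the regular orbit we take $(e',h')=(e,h)$. The flow $\sA\mapsto2^{-r}(2^{rh'}\cdot\sA)$ preserves the Slodowy slice $e'+\ker\ad f'$ and contracts it to $e'$ by a factor at most $2^{-r}$.

Choose $g_0\in G$ with $g_0\cdot A_0^\circ$ in the slice at $e$. We call $g_r=a_rg_0$ \emph{the ray}. For the ray, or for any other sequence $(g_r)$, put
\[
\sA_r=2^{-r}g_r\cdot A_0^\circ,\qquad u_r(\omega)=\exp\sum_{j=1}^{n-1}\omega_j(\sA_r^j)^\circ .
\]
The group $u_r(\R^{n-1})$ preserves $g_r\mu$. Conjugation by $g_{r+s}g_r^{-1}$ sends $u_r(\omega)$ to $u_{r+s}(2^s*\omega)$. A \emph{leg} is an interval $[r',r'']$ on which $g_{r+1}=2^{h'}g_r$ and $\sA_r=e'+O(2^{r'-r})$ for one of the triples. The ray is a single leg.

\begin{lemma}\label{lem:path}
Let $B\in X(\R)$ with $|B|\ll2^t$.
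\begin{enumerate}
\item If $2^{-t}B$ lies in a fixed compact set of regular matrices, then $B=g\,a_tg_0\cdot A_0$ with $g$ bounded.
\item Suppose $|(2^{-t}B^\circ)^{n-1}|\ge2^{-\kappa}$, where $0\le\kappa\le t/2$. There is a sequence $(g_r)_{0\le r\le t}$ with $g_t\cdot A_0=B$ which agrees with the ray for $r\le t-\kappa-O(1)$. The $\sA_r$ and $g_{r+1}g_r^{-1}$ are bounded, and all but $O(1)$ times lie in one of $O(1)$ legs.
\end{enumerate}
\end{lemma}
\begin{proof}
Two regular matrices with the same characteristic polynomial are conjugated by matching their cyclic bases. This proves (1).

For (2) we work backwards from $r=t$. The conjugates of a slice cover a neighbourhood of its nilpotent orbit. So if $\sA_r$ is close enough to a given nilpotent matrix, a bounded conjugation moves it into the unit ball about $e'$ in a slice. If $e'=e$, we have reached the ray, after multiplying the $g_r$ on the right by an element of $G_{A_0}$. Otherwise we run the flow backwards for as long as the point stays in this ball. The eigenvalues of $\sA_r$ are $O(2^{-r})$. If $r$ is still large at the end, the point is thus close to the compact set of nilpotent elements of the slice whose distance from $e'$ lies in $[2^{-n},1]$. Their orbits have larger dimension than that of $e'$.

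By compactness and descending induction on this dimension, at most $n^2$ legs bring us either to the ray or to a time $O(1)$. For $e'\ne e$, the eigenvalues of $\ad h'$ are at most $n-2$, so each backward step at least doubles $|\sA_r^{n-1}|$. Such legs therefore have total length at most $\kappa+O(1)$, and the ray is reached.
\end{proof}

\section{An entropy inequality}\label{sec:linear}
\subsection{Stable modules}
\begin{definition}
A \emph{module} is a finite dimensional $\frac12\Z$-graded real vector space $\fs$ with commuting operators $E_1,\dots,E_{n-1}$, where $E_j$ has degree $j$. Put $u(\omega)=\exp\sum\omega_jE_j$, and let $a^s$ act by $2^{\lambda s}$ in degree $\lambda$. We write $\fs[v]$ for $\fs$ with all degrees raised by $v$. The \emph{weight} $\wt W$ of a graded subspace is the sum of its degrees, with multiplicity.

A set $S\subset\{1,\dots,n-1\}$ is \emph{$\Lambda$-large} if $\sum_{j\notin S}j<\Lambda$. A \emph{$\Lambda$-submodule} is a graded subspace of $\fs\otimes\CC$ which is invariant under $\{E_j\}_{j\in S}$ for some $\Lambda$-large $S$. We call $\fs$ \emph{$\Lambda$-stable} if every $\Lambda$-submodule $W$ satisfies $\wt W\ge\wt\fs$.
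\end{definition}

Each pair $(e',h')$ makes $\R^n$ and $\fg$ into modules, with the grading given by $h'$ and with $E_j$ given by $e'^j$. A direct sum of $\Lambda$-stable modules is $\Lambda$-stable.

\begin{lemma}\label{lem:alg}
There is an absolute $c_0>0$ such that the following hold with $\Lambda_n=\max(1,c_0n^2)$.
\begin{enumerate}
\item For the pair $(e,h)$, the modules $\fg$ and $(\fg/\fu)[\frac12]$ are $\Lambda_n$-stable.
\item For the pair $(e,h)$, a $\Lambda_n$-submodule of $\R^n$ of dimension $k$ has weight at least $k(n-k)/2n$.
\item For every pair $(e',h')$ and every integer $1\le j<n$, the module $\fg[-j]$ is $j$-stable.
\end{enumerate}
\end{lemma}
The proof is given in Appendix \ref{app:alg}.

For an arbitrary subspace $W$ of dimension $k$, let $\wt^+W$ be the highest degree occurring in the line $\bigwedge^kW$. It is the weight of $\lim_{s\to\infty}a^sW$.

\begin{lemma}\label{lem:cover}
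Suppose that every $\Lambda$-submodule of dimension $k$ has weight at least $\vartheta$. Uniformly over subspaces $W$ of dimension $k$, the set
\[
Y_W=\{\omega\in\R^{n-1}\mid\wt^+u(\omega)W<\vartheta\}
\]
meets the closures of $O(2^{(d-\Lambda)s})$ cells of level $s$ in $\square$.
\end{lemma}
\begin{proof}
The set $Y_W$ is algebraic of bounded degree. We first show that its projection to $\R^{S'}$ is null whenever $S'$ is $\Lambda$-large.

If not, $Y_W$ contains a manifold which submerses to $\R^{S'}$ and on which all coordinate projections have constant rank. Let $S$ be the set of $j$ for which $(\omega_i)_{i\ge j}$ has larger rank there than $(\omega_i)_{i>j}$. Then $|S\cap[j,n)|\ge|S'\cap[j,n)|$ for all $j$, so $S$ is $\Lambda$-large. Near a point $\omega^0$, the $\omega_i$ with $i\in S$ are coordinates, and every other $\omega_j$ is a smooth function of those with $i>j$. Hence the dilates of the manifold by $\omega\mapsto2^s*(\omega-\omega^0)$ converge to $\R^S$.

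It follows that $\lim a^su(\omega^0)W$ belongs to the complex projective variety
\[
\{W'\mid\wt^+u(\omega)W'<\vartheta\text{ for all }\omega\in\CC^S\}.
\]
The connected solvable group generated by the grading torus and $u(\CC^S)$ preserves this variety. Borel's fixed point theorem gives a $\Lambda$-submodule of weight less than $\vartheta$, a contradiction.

Now translate the grid generically, which changes the count by a bounded factor. In each closed cell meeting $Y_W$, choose a face of least dimension meeting $Y_W$. This face contains a connected component of the intersection of $Y_W$ with its affine span. The span is obtained by fixing the coordinates in some set $S'$, and $S'$ is not $\Lambda$-large by genericity. There are $O(2^{(d-\Lambda)s})$ such affine spaces. Each contains $O(1)$ components, by the Milnor--Thom bound.
\end{proof}

\subsection{The inequality}
We use the localized Brascamp--Lieb inequality \cite{BCCT}, \cite[Theorem 2.1]{BBFL}. Let $\pi_i$ be linear surjections and $p_i\in[0,1]$, and suppose that
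\begin{equation}\label{eq:BL}
\sum_ip_i\codim\pi_iW\le\codim W\quad\text{for every subspace }W.
\end{equation}
Then $\int_{|z|\le1}\prod f_i(\pi_iz)^{p_i}dz\ll\prod(\int f_i)^{p_i}$ for all $f_i\ge0$, locally uniformly in the $\pi_i$. Let $Z$ lie in a unit cube, add uniform noise of size $2^{-l}$, and let $f_i$ be the density of the image under $\pi_i$. Jensen's inequality gives
\begin{equation}\label{eq:BLent}
\sum_ip_i\big(l\rk\pi_i-H_l(\pi_iZ)\big)\le l\dim\fs-H_l(Z)+O(1).
\end{equation}

Below, $\avg_x$ is the average over the integers $0\le x<s^2$.

\begin{proposition}\label{prop:linear}
Let $\fs$ be $\Lambda$-stable, where $\Lambda\le d$, and let $\eps>0$. There is $C_\eps=C_\eps(\fs)$ with the following property. Let $s\ge s_0$ be integers with $s$ even, and put $k=\lceil C_\eps2^{(d-\Lambda)s_0}\rceil$. Let $Z$ be a bounded random vector in $\fs$, and let $\omega\in\square$ be a random vector with at most $2^{ds}$ values. Suppose that $\PP(\omega\in Y(Z))\le p$ whenever $Y(Z)$ is a union of at most $k$ cells of level $s_0$, depending on $Z$. Then
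\[
\avg_x\big[H_x(a^su(\omega)Z\mid\omega)-H_x(Z\mid\omega)\big]\ge(\wt\fs-\eps-C_\eps p)s-O_{\eps,s_0}(1).
\]
\end{proposition}
\begin{proof}
Choose an integer $M\ge1$ with all degrees in $[-M/2,M/2]$, and put $l=s/2$. For $-M<i\le M$, let $\pi_i$ be the projection onto the degrees $\ge i/2$. For every subspace $W$,
\[
\sum_i\codim\pi_iu(\omega)W=M\codim W+2\big(\wt\fs-\wt^+u(\omega)W\big).
\]
The left side is always at most $2M\codim W$. It is at most $M\codim W$ outside the set $Y_W$ defined with $\vartheta=\wt\fs$.

By Lemma \ref{lem:cover}, we may choose $C_\eps$ so that each $Y_W$ meets at most $\eps k$ closed cells of level $s_0$. Call $(\omega^1,\dots,\omega^k)$ \emph{spread} if at most $\eps k$ entries share their cell with another entry. For a spread tuple, or a limit of such tuples, each $Y_W$ contains at most $2\eps k$ entries. So the maps $\pi_iu(\omega^\nu)$ satisfy \eqref{eq:BL} with all exponents equal to $((1+2\eps)Mk)^{-1}$. By \eqref{eq:BLent} and compactness, every random $Z'$ in a unit cube satisfies
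\begin{equation}\label{eq:layer}
\frac1k\sum_{\nu,i}H_l(\pi_iu(\omega^\nu)Z')\ge MH_l(Z')+s\wt\fs-O(\eps s)-O_{\eps,s_0}(1).
\end{equation}

Let $\omega^1=\omega,\omega^2,\dots,\omega^k$ be copies of $\omega$ that are conditionally independent given $Z$. Each shares its cell with another with probability at most $p$. So the tuple is spread with probability at least $1-p/\eps$. Apply \eqref{eq:layer} to $2^xZ$, conditioned on $Z_x$ and on the tuple, and take expectations.

On the left, dropping the conditioning on the other copies can only increase each term. On the right, dropping the conditioning on $\omega'=(\omega^2,\dots,\omega^k)$ increases the entropy by $I(Z_{x+l};\omega'\mid\omega)-I(Z_x;\omega'\mid\omega)$. This telescopes, and its average over $x$ is at most $l\cdot kds/s^2=O(k)$. Therefore
\begin{multline}\label{eq:avglayer}
\avg_x\Big[\sum_iH_{x+l}(\pi_iu(\omega)Z\mid Z_x,\omega)-MH_{x+l}(Z\mid Z_x,\omega)\Big]\\
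\ge s\wt\fs-O\big((\eps+p/\eps)s\big)-O_{\eps,s_0}(1).
\end{multline}

Up to $O(1)$ choices, $(a^su(\omega)Z)_x$ and $\omega$ determine $Z_{x-Ml}$ and all the $(\pi_iu(\omega)Z)_{x+il}$. By the chain rule, the difference in the statement is at least
\[
\sum_iH_{x+il}\big(\pi_iu(\omega)Z\mid Z_{x+(i-1)l},\omega\big)-\sum_{i\le0}H_{x+il}\big(Z\mid Z_{x+(i-1)l},\omega\big)-O(1).
\]
Each term is $O(s)$, so shifting $x$ by $O(s)$ changes its average by $O(1)$. We conclude by \eqref{eq:avglayer}, after rescaling $\eps$.
\end{proof}

\section{Entropy of translated torus orbits}\label{sec:flat}
\subsection{The entropy deficit}
Let $V=0$ or $V=\fg$, and put $V_\Z=V\cap M_n(\Z)$. Set $L=G\ltimes V$ and $[L]=L/(\Gamma\ltimes V_\Z)\supset[G]$. The case $V=\fg$ is needed only in Section \ref{sec:app}. We write $m$ both for the invariant probability measure on $[L]$ and for the compatible Haar measure on $L$. For a random point $y\in[L]$, let $D(y)\ge0$ be the relative entropy of its law with respect to $m$.

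\begin{lemma}\label{lem:compare}
Let $\bg,\bg'$ be random elements of compact sets $E,E'\subset L$, each independent of $y$. If $\bg$ has density at most $1/v$, then
\[
D(\bg^{-1}y)\le D(\bg'^{-1}y)+\log\big(m(EE^{-1}E')/v\big).
\]
\end{lemma}
\begin{proof}
Lift the law of $y$ to a periodic measure $\nu$ on $L$, and put $\nu_b(F)=\nu(F\tilde b)$ for any lift $\tilde b$ of $b\in[L]$. Then $\int\nu_b(F)\,dm(b)=m(F)$. The density of $\bg^{-1}y$ at $b$ is at most $\nu_b(E)/v$, so
\[
D(\bg^{-1}y)\le\E\log\big(\nu_y(EE^{-1})/v\big).
\]
We may assume that $b'=\bg'^{-1}y$ has a density $f'$. We have $\nu_y(EE^{-1})\le\nu_{b'}(EE^{-1}E')$, and the expectation of $\nu_{b'}(EE^{-1}E')/f'(b')$ is at most $m(EE^{-1}E')$. Jensen's inequality finishes the proof.
\end{proof}

Let $t'$ be the least multiple of $s_0$ with $t'\ge t$. A nonempty union $\cC\subset\square$ of cells of level $t'$ is \emph{$s_0$-uniform} if the following holds for each multiple $r<t'$ of $s_0$: all cells of level $r$ meeting $\cC$ contain the same number $2^{(d-\beta_r)s_0}$ of cells of level $r+s_0$ meeting $\cC$. Bourgain's regularization, that is, dyadic pigeonholing from the finest level upwards, shows that every union of cells of level $t'$ has a uniform subset of relative measure at least $(2ds_0+2)^{-t'/s_0}$.

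Fix a uniform $\cC$ of measure at least $2^{-\Delta}$, so that $s_0\sum\beta_r\le\Delta$. Let $\zeta$ be uniformly distributed in $\cC$. Fix $x^*\in G_{A_0}\Gamma/\Gamma$ and $\alpha\in\R$, with $\alpha=0$ if $V=0$. Along the ray, or along a path from Lemma \ref{lem:path}, consider the random point
\[
y_r=u_r(2^r*\zeta)\,g_r\,(\alpha A_0^\circ)\,x^*\in[L],
\]
where $\alpha A_0^\circ$ is viewed in $V\subset L$. All estimates will be uniform in $x^*$ and $\alpha$.

\begin{definition}
For $\sigma,\tau\ge0$, let $\cB(\sigma,\tau)\subset\fg\oplus V$ be the product of the balls of radii $2^{-\sigma}$ and $2^{-\tau}$. The \emph{deficit} is
\[
D_r(\sigma,\tau)=D\big((u_r(\omega)\exp Z)^{-1}y_r\big),
\]
where $\omega\in\square$ and $Z\in\cB(\sigma,\tau)$ are uniform and $\omega,Z,\zeta$ are independent. For $V=0$ we write $D_r(\sigma)$.
\end{definition}

Lemma \ref{lem:compare}, applied to $u_r(\omega)^{-1}y_r$, gives
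\begin{equation}\label{eq:mono}
D_r(\sigma',\tau')\le D_r(\sigma,\tau)+O\big(1+(\sigma'-\sigma)_++(\tau'-\tau)_+\big).
\end{equation}

\subsection{One step}
Given a step length $s$, put $\bar D_r(\sigma,\tau)=\avg_xD_r(\sigma+x,\tau+x)$ and
\[
\iota_r=H_{\rm diff}(\zeta-2^{-r}*\omega)-H_{\rm diff}(\zeta-2^{-r-s}*\omega).
\]
Then $\bar D_r=D_r+O_s(1)$. Over consecutive steps the $\iota_r$ telescope, and their sum is at most $\Delta+O(1)$.

\begin{lemma}\label{lem:step}
Let $\eps>0$. Take $s_0$ large, and then $s$ a large even multiple of $s_0$. Suppose that $s_0\mid r$, that $[r,r+s]$ lies in a leg starting at $r'$, and that $r-r'$, $\sigma$ and $\tau$ are large in terms of $s$. Then
\[
\bar D_{r+s}(\sigma+vs,\tau+v's)\le\bar D_r(\sigma,\tau)+\iota_r+\eps s
\]
in each of the following cases:
\begin{enumerate}
\item $v=v'=-n$;
\item the leg is the ray, $\beta_r\le\Lambda_n/2$, and $(v,v')=(\frac12,0)$;
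\item $V=0$ and $v=-j$, where $j$ is an integer with $\beta_r+1\le j<n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b=(u_r(\omega)\exp Z)^{-1}y_r$, for any $Z$ independent of $(\omega,\zeta)$. Write $\omega=\omega'+2^{-s}*\omega''$, where $\omega'$ is the corner of a cell of level $s$ and $\omega''\in\square$. The point $b$ is a function of $Z$ and $\zeta'=\zeta-2^{-r}*\omega$, and
\begin{equation}\label{eq:cost}
I(\omega';Z,b)\le I(\omega';\zeta')=\iota_r.
\end{equation}
With $g=g_{r+s}g_r^{-1}u_r(\omega')$, we also have
\begin{equation}\label{eq:push}
gb=\big(u_{r+s}(\omega'')\exp(\Ad(g)Z)\big)^{-1}y_{r+s}.
\end{equation}

For (1), take $Z$ uniform in $\cB(\sigma,\tau)$. Conditioning on $\omega'$ raises $D(b)$ on average by $I(\omega';b)\le\iota_r$. Since $\Ad(g)Z\in O(1)\cB(\sigma-ns,\tau-ns)$, the claim follows from \eqref{eq:push} and Lemma \ref{lem:compare}.

In case (2), let $\fs=(\fg/\fu)[\frac12]\oplus V$ and $\Lambda=\Lambda_n$, and identify $\fg/\fu$ with a graded complement of $\fu$. In case (3), let $\fs=\fg[-j]$ and $\Lambda=j$. Let $P$ be the map multiplying $\fg$ by $2^{-\sigma}$ and $V$ by $2^{-\tau}$. Take $Z$ uniform in a dyadic cube of side $2^{3ns}$ at the origin of $\fs$, and use $PZ$ in place of $Z$ in the definition of $b$. Consider the discrete variables
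\[
\cP=Z_x,\qquad\cP'=\big(\omega',(a^su(\omega')Z)_x\big).
\]
We claim that, on each of their atoms,
\begin{align}
D(b\mid\cP)&\le D_r(\sigma+x,\tau+x)+O(1),\label{eq:old}\\
D(b\mid\cP')&\ge D_{r+s}(\sigma+vs+x,\tau+v's+x)-O(1),\label{eq:new}
\end{align}
with constants independent of $s$.

Fix a point $Z^0$ of the atom. Translating $b$ by $\exp PZ^0$ does not change $D$. It replaces $\exp PZ$ by $\exp P(Z-Z^0+O_s(2^{-\sigma}))$. Also, $u_r$ and $u_{r+s}$ differ from their limits on the leg by $O(2^{r'-r})$. By hypothesis, these errors are far below all the scales involved.

In case (3), the claims now follow from \eqref{eq:push} and Lemma \ref{lem:compare}, applied to $u_r(\omega)^{-1}y_r$ and to $u_{r+s}(\omega'')^{-1}y_{r+s}$. In case (2), we apply that lemma to $y_r$ and $y_{r+s}$ themselves. Here $u_r$ is uniformly an embedding, so the sets
\[
E=u_r([-2,2]^{n-1})\exp\big(O(1)\cB(\sigma+x,\tau+x)\big)
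\]
satisfy $m(EE^{-1}E)\ll m(E)$. The random group elements on both sides of \eqref{eq:old} lie in such a set and have density $O(1/m(E))$. On an atom of $\cP'$, the vector $\Ad(g)P(Z-Z^0)$ lies in $O(1)\cB(\sigma+vs+x,\tau+v's+x)$, modulo a small element of the Lie algebra of $u_{r+s}$. So the group element in \eqref{eq:push} lies in the analogous set at time $r+s$. This gives \eqref{eq:new}.

Next, $\E D(b\mid\cP)=D(b)+H(\cP)-H(\cP\mid b)$, and likewise for $\cP'$. Counting atoms gives
\[
H(\cP')-H(\cP)\le ds+s\wt\fs+O(1).
\]
By the chain rule and \eqref{eq:cost},
\[
H(\cP'\mid b)-H(\cP\mid b)\ge ds-\iota_r+H_x(a^su(\omega')Z\mid\omega',b)-H_x(Z\mid\omega',b).
\]
We apply Proposition \ref{prop:linear} conditionally on $b$, as Lemma \ref{lem:alg} permits. It remains to bound the mean value of $p$.

Suppose that $Q$ cells of level $r$ meet $\cC$. Then $\zeta'$ lies in a set of measure $O(Q2^{-dr})$, and each cell of level $r+s_0$ contains $\zeta$ with probability at most $Q^{-1}2^{(\beta_r-d)s_0}$. If $Y(z)$ is a union of at most $k$ cells of level $s_0$, then
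\[
\PP(\omega\in Y(\zeta'))=2^{dr}\int\PP\big(\zeta\in z+2^{-r}*Y(z)\big)\,dz\ll k2^{(\beta_r-d)s_0}\ll_\eps2^{-s_0/2}.
\]
The same bound holds when $Y$ depends on $(Z,b)$. So the term $C_\eps p$ is small for large $s_0$, and the lemma follows.
\end{proof}

\subsection{Returning from the cusp}
For a unimodular lattice $y\in[G]$, give each primitive sublattice of rank $0<k<n$ the \emph{value} $-\log(\text{covolume})/(k(n-k))$. Let $\hgt(y)$ be the maximum of $0$ and these values. This is a height of the kind used in \cite{EMM}. The injectivity radius at $y$ is at least $2^{-O(1+\hgt y)}$, so
\begin{equation}\label{eq:start}
D_r(\sigma)\ll1+\sigma+\E\hgt(y_r).
\end{equation}
On the ray, each value changes by at most $s/2$ in time $s$.

\begin{lemma}\label{lem:cusp}
In case (2) of Lemma \ref{lem:step}, with $V=0$, the following holds with probability $1-O(2^{-s_0/2})$: if $\hgt(y_r)\ge n^2s$, then $\hgt(y_{r+s})\le\hgt(y_r)-s/4n$.
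\end{lemma}
\begin{proof}
Condition on the cell of level $r$ containing $\zeta$. Then $y_r=u_r(\omega)y$ with $y$ fixed, and $\omega$ is equidistributed among $2^{(d-\beta_r)s_0}$ cells of level $s_0$.

Suppose $\hgt(y)\ge n^2s-O(1)$. For each $k$, at most one primitive sublattice of rank $k$ has value at least $\hgt(y)-s$. Indeed, the intersection and the sum of two such would have ranks $k\mp i$ with $i\ge1$. Submultiplicativity of covolumes would then give $k(n-k)(\hgt y-s)\le(k(n-k)-i^2)\hgt y$, which is false. All other sublattices have value at most $\hgt(y_r)-s/2+O(1)$ after the step.

Let $W$ be the span of one of the distinguished sublattices. We use Lemma \ref{lem:alg}(2), Lemma \ref{lem:cover} and the compactness of the Grassmannian. Outside $O(2^{(d-\Lambda_n)s_0})$ cells, a unit vector of $\bigwedge^ku_r(\omega)W$ has a component of norm $\gg_{s_0}1$ in the degrees $\ge k(n-k)/2n$. Its value then drops by at least $s/2n-O_{s_0}(1)$.
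\end{proof}

\subsection{The large deviation estimate}
\begin{proposition}\label{prop:flat}
There is an absolute $C$ with the following property. Let $\eps>0$, take $s_0$ large and then $t$ large, and put $\varrho=C\Delta/n+\eps t$.
\begin{enumerate}
\item On the ray, $D_r(\sigma)\le\Delta+\eps t$ whenever $r\le t$ and $0\le\sigma\le r/2-\varrho$.
\item On the ray, for $r\le t$ and $\sigma,\tau\ge\varrho$,
\[
D_t\big(\sigma+\tfrac{t-r}2-\varrho,\ \tau-\varrho\big)\le D_r(\sigma,\tau)+\Delta+\eps t.
\]
\item On a path from Lemma \ref{lem:path}(2), $D_t(\sigma)\le\Delta+\eps t$ whenever $0\le\sigma\le t/2-C(\kappa+\Delta)-\eps t$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $s$ as in the two lemmas, with $\eps/2$ in place of $\eps$. By averaging, some residue class modulo $s$ of multiples $r$ of $s_0$ has $s\sum\beta_r\le\Delta$. Cut the time interval into steps at these $r$. There are $O_s(1)$ steps which are incomplete, are not inside a leg, or are too near the start of one. For these, the proof of Lemma \ref{lem:step}(1) applies with a loss of $O_s(1)$ in the scales and in the deficit.

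Call a step of the ray \emph{bad} if it is one of these or if $\beta_r>\Lambda_n/2$. The bad steps have total length at most $C\Delta/n^2+O_s(1)$. We iterate Lemma \ref{lem:step}, using case (1) at bad steps and case (2) at the others. This proves (2).

For (1) we need a suitable starting time. By the maximal inequality, there is a cutting time $r^*\le C\Delta/n+O_s(1)$ such that bad steps have density at most $1/4n$ in every run of steps beginning or ending at $r^*$. Consider the steps between $r^*$ and the last earlier cutting time at which the height is below $n^2s$. Those where the conclusion of Lemma \ref{lem:cusp} holds lower the height by $s/4n$. The others raise it by at most $s/2$. Hence
\[
\E\hgt(y_{r^*})\ll s+2^{-s_0/2}t.
\]
By \eqref{eq:start}, $D_{r^*}(\sigma^*)\le\eps t/4$ for a large constant $\sigma^*=\sigma^*(s)$. Now iterate from $r^*$. By the density condition, the scale never falls below $\sigma^*-O_s(1)$, so Lemma \ref{lem:step} remains applicable. At time $r$ the scale is at least $r/2-\varrho$, and (1) follows from \eqref{eq:mono}.

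For (3), continue this iteration after the path leaves the ray. Use case (3) with $j=\lceil\beta_r\rceil+1$, or case (1) if this $j$ is at least $n$. The scale decreases by at most $\Delta+2\kappa+O_s(1)$.
\end{proof}

\section{Main Result}\label{sec:main}
\subsection{From entropy to equidistribution}
A function on $[L]$ is \emph{smooth at scale $(\sigma,\tau)$} if its iterated left derivatives of each order $k\ge0$ along elements of $\cB(\sigma,\tau)$ are $O_k(1)$. Put $\mu_t=g_t(\alpha A_0^\circ)\mu$.

\begin{lemma}\label{lem:convert}
Let $\sigma,\tau,\Delta,D_*$ be fixed positive multiples of $t$. Suppose that, for all large $s_0$ and then all large $t$, we have $D_t(\sigma,\tau)\le D_*$ for every $x^*$ and every $s_0$-uniform set of measure at least $2^{-2\Delta}$. Let $\Psi$ be smooth at scale $(\sigma-\eps t,\tau-\eps t)$ for some fixed $\eps>0$, with $\|\Psi\|_2^2\ll2^{-D_*-3\Delta}$. Then $\mu_t(\Psi)\ll2^{-\Delta}$.
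\end{lemma}
\begin{proof}
The eigenvalues of $\sA_t$ are $O(2^{-t})$. Unitary triangularization therefore gives $|u_t(\omega)|\ll(1+|\omega|)^n$ for $|\omega|\le2^t$. Put $\eps'=\eps/4n$, and average $\Psi$ over the elements $u_t(2^{\eps't}\omega)$ against a smooth bump in $\omega$. This preserves $\mu_t(\Psi)$ and does not increase $\|\Psi\|_2$.

For each $y$, consider $\Psi(u_t(\omega)\exp(Z)y)$ as a function on $[-2,2]^{n-1}\times\cB(\sigma,\tau)$, and let $\Psi^*(y)$ be the supremum of its absolute value. After rescaling the domain to unit size, its $k$-th derivatives are $O_k(2^{-k\eps't})$. It is thus within $O(2^{-D_*-3\Delta})$ of a polynomial of bounded degree. On such polynomials the supremum and $L^2$ norms are comparable. Hence $\|\Psi^*\|_2^2\ll2^{-D_*-3\Delta}$, and the set $F=\{\Psi^*\ge2^{-\Delta}\}$ has $m(F)\ll2^{-D_*-\Delta}$.

Suppose that $\mu_t\{|\Psi|\ge2^{-\Delta}\}>2^{-\Delta}$. For some $x^*$, the $\zeta\in\square$ with $|\Psi(y_t)|\ge2^{-\Delta}$ then have measure at least $2^{-\Delta}$. From the cells meeting this set, extract a uniform $\cC$ of measure at least $2^{-2\Delta}$. The random point defining $D_t(\sigma,\tau)$ lies in $F$. So $D_t(\sigma,\tau)\ge-\log m(F)>D_*$, a contradiction. Since $\Psi$ is bounded, the lemma follows.
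\end{proof}

\begin{lemma}\label{lem:decay}
Let $\pi$ be a unitary representation of $\mathrm{SL}_n(\R)$ without invariant vectors. Let $R\ge1$, and let $\varphi$ be a vector whose derivatives of each order $k\ge0$ have norm $O_k(R^k)$.
\begin{enumerate}
\item If $g$ has singular values $\lambda_1\ge\dots\ge\lambda_n$ and $1\le k\le n/2$, then $\langle\pi(g)\varphi,\varphi\rangle\ll R^{2k}(\lambda_1\cdots\lambda_k)^{-1/4}$.
\item On the ray, for $0\le q\le t/n$ and with $c_1=1/1600$,
\[
\int_{[-1,1]^{n-1}}|\langle\pi(u_t(2^q*\omega))\varphi,\varphi\rangle|\,d\omega\ll R^n2^{-c_1n^2q}.
\]
\end{enumerate}
The constants do not depend on $\pi$.
\end{lemma}
The proof is given in Appendix \ref{app:decay}.

On the ray, define
\[
\mathcal A_q\Phi(y)=\int_\square\Phi(u_t(2^q*\omega)y)\,d\omega.
\]
Then $\mu_t(\mathcal A_q\Phi)=\mu_t(\Phi)$. For $q\le t/n$, the elements $u_t(2^q*\omega)=a_qu_{t-q}(\omega)a_{-q}$ have adjoint norm $O(2^{2nq})$. So $\mathcal A_q$ raises the scales of smoothness by at most $2nq$.

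\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{thm:smooth}]
In \eqref{eq:unfold}, $B$ ranges over a set of measure $O(T^d)$ to which Lemma \ref{lem:path}(1) applies. After replacing $\psi$ by a bounded translate, we may assume that $B=g_t\cdot A_0$ is on the ray.

Take $\theta=c_1/40$ and $q=t/20n$, and put $\Psi=\mathcal A_q(\Phi_B-m(\Phi_B))$. This function is smooth at scale $(\theta+\frac1{10})t$. By Lemma \ref{lem:decay}(2), $\|\Psi\|_2^2\ll2^{-c_1nt/40}$. Let $\Delta=cnt$ with $c$ small. For uniform sets of measure at least $2^{-2\Delta}$, Proposition \ref{prop:flat}(1) gives $D_t(t/4)\le3\Delta$. Lemma \ref{lem:convert} now yields $\mu_B(\Phi_B)-m(\Phi_B)\ll T^{-cn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $\delta$ be a small absolute constant. Squeeze the indicator function of the unit ball between two $T^\delta$-smooth functions $w$ which agree with it outside an $O(T^{-\delta})$-neighbourhood of the sphere. By Lemma \ref{lem:vol}, both satisfy $J(w(\cdot/T))=\fc T^d+O(T^{d-\delta})$. At a cost of $O(T^{d-\delta}\log^nT)$ in \eqref{eq:unfold}, we may also assume that Lemma \ref{lem:path}(2) applies to $B$ with $\kappa=\delta t$.

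The matrix $F=(\sA_t^{n-1})^\circ$ satisfies $2^{-\delta t}\ll|F|\ll1$, and $F^2=O(2^{-t})$ by the Cayley--Hamilton theorem. So $\exp(xF)=1+xF+O(1)$ for $|x|\le2^{t/4}$. Let $\Psi$ be the average of $\Phi_B-m(\Phi_B)$ over the elements $\exp(xF)$ with $0\le x\le2^{t/10}/|F|$. These elements preserve $\mu_B$.

The function $\Psi$ is smooth at scale $(\delta+\frac15)t$. Lemma \ref{lem:decay}(1) with $k=1$ gives $\|\Psi\|_2^2\ll2^{2\delta t-t/40}$. Take $\Delta=\delta t$. Proposition \ref{prop:flat}(3) gives $D_t(t/4)\le3\Delta$ for uniform sets of measure at least $2^{-2\Delta}$. By Lemma \ref{lem:convert}, $\mu_B(\Psi)\ll T^{-\delta}$. This proves the theorem with $\delta/2$ in place of $\delta$.
\end{proof}

\section{Application: counting in polytopes}\label{sec:app}
Put $\theta_0=\theta/10$ and $k_0=\lceil1/\theta_0\rceil$, and let $0<\eta\le\theta_0$. For a linear form $\xi$, and a weight $w$ supported in a fixed compact set of regular matrices, define
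\[
S(w,\xi)=\sum_{A\in X(\Z)}w(A/T)\,\be(\xi(A^\circ)).
\]
To bound this sum, we may again assume in \eqref{eq:unfold} that $B=g_t\cdot A_0$ is on the ray. Write $\phi(g)=\psi(g)w(g^{-1}\cdot B/T)$.

Let $\Gamma_\ell$ be the stabilizer in $\Gamma$ of a nonzero linear form $\ell$ on $\fg$. It has infinite index, so $L^2(G/\Gamma_\ell)$ has no invariant vectors. Majorize $|\phi|$ by a fixed smooth function and apply Lemma \ref{lem:decay}(2) with $R=1$. Uniformly in $\ell$, and without any smoothness of $w$, we get
\begin{equation}\label{eq:diag}
\int_{[-1,1]^{n-1}}\sum_{\gamma\in\Gamma_\ell}\int_G|\phi(u_t(2^q*\omega)g\gamma)\phi(g)|\,dg\,d\omega\ll2^{-c_1n^2q}.
\end{equation}

\subsection{Frequencies below $T^{-1/2}$}
\begin{proposition}\label{prop:low}
Fix at most $k_0$ integral linear forms $\ell_i$ that are independent on $\fg$. Let $\xi=\sum\alpha_i\ell_i$, where $T^{\theta-1}\ll\max|\alpha_i|\ll T^{-1/2-\eta}$, and let $w$ be $T^{\theta_0}$-smooth. Then $S(w,\xi)\ll T^{d-c\eta n}$.
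\end{proposition}
\begin{proof}
Take $nq=\eta t/4k_0$. Then $\Psi=\mathcal A_q\Phi_B$ is smooth at scale $(1-\eta)t/2$. By Proposition \ref{prop:flat}(1) and Lemma \ref{lem:convert}, it suffices to prove $\|\Psi\|_2^2\ll T^{-c\eta n}$.

Identify $\fg$ with its dual by the trace form. For $u=u_t(2^q*\omega)$, the inner product of $\Phi_B(u\,\cdot)$ with $\Phi_B$ is
\[
\sum_{\gamma\in\Gamma}\int_G\phi(ug\gamma)\overline{\phi(g)}\,\be\big(2^t\tr((g\cdot\xi_\gamma)\sA_t)\big)\,dg,\qquad\xi_\gamma=\gamma\cdot\xi-\xi.
\]
Only $\gamma$ of adjoint norm $O(2^{2nq})$ contribute. By Dirichlet's theorem, $\xi=\alpha'(\ell+O(2^{-3nq}))$, where $\ell\ne0$ is integral and $|\alpha'|\gg2^{-3k_0nq}|\xi|$. The terms with $\gamma\in\Gamma_\ell$ are bounded by \eqref{eq:diag}. For the others, $|\xi_\gamma|\gg|\alpha'|$, so $2^t|\xi_\gamma|\gg T^{9\theta_0}$.

Put $Y=g\cdot\xi_\gamma/|\xi_\gamma|$. The normalized gradient of the phase is $[Y,\sA_t]$. A nonzero adjoint orbit has dimension at least $2n-2$, and $\ker\ad e$ has dimension $n-1$. By compactness, the derivative of the gradient therefore has $n-1$ singular values $\gg1$. In any ball of radius $T^{-2\theta_0}$, the set where the gradient is $O(T^{-3\theta_0})$ thus has relative measure $O(T^{-\theta_0(n-1)})$.

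The amplitude is $T^{2\theta_0}$-smooth, so the complement of this set contributes a negligible amount, by repeated integration by parts. Finally, the $T^{-2\theta_0}$-neighbourhoods of the supports of the amplitudes lie in a fixed compact set and have bounded overlap as $\gamma$ varies. These terms therefore contribute $O(T^{-\theta_0(n-1)})$ in total.
\end{proof}

\subsection{Frequencies above $T^{-1/2}$}
We now take $V=\fg$. The fibre coordinate of $y_r$ records $\alpha A^\circ$ modulo $V_\Z$. The next lemma converts entropy at a fine scale in $[G]$ into entropy in the fibre. Proposition \ref{prop:flat}(2) will then preserve it until time $t$.

\begin{lemma}\label{lem:create}
On the ray, let $|\alpha|2^r=2^\rho$, $K\ge1$, $\tau>0$ and $(2K+1)\tau\le\rho\le r$. Then
\[
D_r(\rho-K\tau,\tau)\le3D_r(\rho+\tau)+\frac{n\tau}{2K}+O(1),
\]
where the deficit on the right is taken in $[G]$.
\end{lemma}
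\begin{proof}
Let $x\in[G]$ be the random point defining $D_r(\rho+\tau)$, and put $v=\alpha2^r\sA_r\in V$. Let $s=K\tau/n$, and let $\cO$ be the image of the unit ball of $\fg$ under $a_s$. Choose an independent $Y\in\fg$ with $|Y|\ll2^{K\tau-\rho}$ such that $\alpha2^r[Y,e]$ is uniform in $\cO\cap[e,\fg]$. Choose an independent $z\in V$, uniform in the ball of radius $2^{-\tau}$. Put $y=z\exp(Y)\,v\,x$.

Since $u_r$ fixes $v$, the point $y$ is obtained from $u_r(\omega)^{-1}y_r$ by an independent element of $\exp(O(1)\cB(\rho-K\tau,\tau))$. By Lemma \ref{lem:compare}, it suffices to bound $D(y)$. We have
\[
y=(v+z')x',\qquad x'=\exp(Y)x,\qquad z'=z+\alpha2^r[Y,e]+O(2^{-\tau}),
\]
where the error depends only on $Y$. Let $\cO'$ be the sum of $\cO\cap[e,\fg]$ and the ball of radius $2^{-\tau}$. Then $z'$ lies in $O(1)\cO'$ and has density $O(1/\vol\cO')$. The degrees of $\fg/[e,\fg]$ are $-1,\dots,1-n$, so
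\[
\frac{\vol(\cO'+\cO)}{\vol\cO'}\ll\prod_{j\ge1}\max(1,2^{\tau-js})\le2^{n\tau/2K}.
\]

Let $\mathcal L(g\Gamma)$ be the number of points of $g\cdot V_\Z$ in the unit ball. Cover the support of $z'$ by $O(\vol(\cO'+\cO))$ translates of $\frac12\cO$. If $x$ had law $m$, then $x'$ would have law $m$ and be independent of $z'$. The point $y$ would then have a density $F\ll2^{n\tau/2K}\mathcal L(a_{-s}x')$. By the data processing inequality,
\[
D(y)\le D(x)+\E\log F(y).
\]
On a Siegel set, $\mathcal L$ is comparable to the reciprocal of the modular factor in Haar measure. Hence $\int\mathcal L^{1/2}dm<\infty$. The variational formula for relative entropy gives
\[
\tfrac12\E\log\mathcal L(a_{-s}x')\le D(x')+O(1)\le D(x)+O(1),
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:high}
Fix an integral linear form $\ell$ which is nonzero on $\fg$. If $T^{-1/2-\eta}\ll|\alpha|\ll T^{-\eta}$ and $w$ is $T^{1/2-2\eta}$-smooth, then $S(w,\alpha\ell)\ll T^{d-c\eta n}$.
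\end{proposition}
\begin{proof}
For $z\in V$ and $g\in G$, define a function on $[L]$ by
\[
\Phi(zg\Gamma)=\sum_{\gamma\in\Gamma}\phi(g\gamma)\,\be\big(\ell((g\gamma)^{-1}\cdot z)\big).
\]
Then $\mu_B(\Phi_B)=\mu_t(\Phi)$. Put $K=8/c_1$, $\tau=\eta t/10K$ and $q=\tau/8n$. The function $\Psi=\mathcal A_q\Phi$ is smooth at scale $(t/2-2\eta t+\tau/4,\ \tau/4)$. By the orthogonality of characters on the fibres and \eqref{eq:diag},
\[
\|\Psi\|_2^2\ll2^{-c_1n\tau/8}.
\]

Let $r=\min(t,\lfloor-2\log|\alpha|-4\tau\rfloor)$ and $2^\rho=|\alpha|2^r$. The range of $\alpha$ gives
\[
(2K+1)\tau\le\rho\le\tfrac r2-2\tau,\qquad\rho+\tfrac{t-r}2\ge\tfrac t2-\eta t-O(1).
\]
Take $\Delta=cn\tau$, and consider a uniform set of measure at least $2^{-2\Delta}$. For small $c$ and $\eps$, we have $\varrho\le\tau/2$ in Proposition \ref{prop:flat}. Apply part (1) of that proposition at time $r$, then Lemma \ref{lem:create}, and then part (2). The result is
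\[
D_t\big(\tfrac t2-\tfrac32\eta t,\ \tfrac\tau2\big)\le9\Delta+\frac{c_1n\tau}{16}.
\]
For small $c$, Lemma \ref{lem:convert} gives $\mu_t(\Psi)\ll2^{-\Delta}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:box}}
For bounded $n$, the upper bound follows from Theorem \ref{thm:ball} on enlarging $C$. So we may assume that $n$ is large. Take $\eta=C/n$, so that Theorem \ref{thm:smooth} and the last two propositions each save a factor $T^2$.

The sets $\cQ\cap T^{-1}X(\R)$ accumulate only at nilpotent matrices. By a partition of unity, it is enough to treat
\[
f(A)=w(A/T)\prod_{i=1}^kF_i(\ell_i(A)),
\]
where $F_i$ is the indicator function of $(-\infty,b_iT]$. Here $w\ge0$ is fixed and smooth, and on its support the characteristic polynomial and $\ell_1,\dots,\ell_k$ together define a submersion. For any bounded $F_i$, this gives
\begin{equation}\label{eq:J}
J(f)=T^d\int_{\R^k}\mathfrak d(1/T,y)\prod_iF_i(Ty_i)\,dy,
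\end{equation}
with $\mathfrak d$ smooth and of compact support in $y$. For the indicator functions, it follows that $J(f)$ is a constant times $T^d$, up to $O(T^{d-1})$.

Fix a smooth decreasing function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. A \emph{cutoff of width $U$} is a translate of its dilate by $U$.

\medskip\noindent\emph{Claim.} Suppose that each $F_i$ is $1$ or a cutoff of width at least $T^{2\eta}$. Suppose that at most $k_0$ widths are below $T^{1-\theta_0}$, and at most one is below $T^{1/2+3\eta}$. Then $N(f)-J(f)\ll T^{d-1}$.

\medskip
Decompose each cutoff of width $U<T^{1-\theta_0}$ dyadically in frequency. Apart from a negligible remainder, we get one piece with frequencies $O(T^{\theta_0-1})$, which we absorb in the weight. We also get $O(\log T)$ pieces with frequencies of size $\Xi/T$, where $T^{\theta_0}\le\Xi\le T^{1+\eta}/U$. Their Fourier transforms have $L^1$ norm $O(1)$.

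Consider a product of pieces, and let $\Xi$ be the largest parameter in it. If $\Xi\le T^\theta$, we apply Theorem \ref{thm:smooth}. Otherwise $J$ is negligible by \eqref{eq:J}. If $T^\theta<\Xi\le T^{1/2-\eta}$, we bound $N$ by Fourier inversion and Proposition \ref{prop:low}. If $\Xi>T^{1/2-\eta}$, this piece comes from the narrowest cutoff, and all other parameters are at most $T^{1/2-2\eta}$. We then invert this piece alone and apply Proposition \ref{prop:high}. This proves the claim.

By a slab of width $U$ we mean a set $|\ell_i(A)-b_iT|\le U$. Its indicator function is majorized by a difference of two cutoffs of width $U$. By the claim and \eqref{eq:J}, the $w$-weighted number of points is $O(T^{d-1+6\eta})$ in each of the following regions:
\begin{enumerate}
\item one slab of width $T^{2\eta}$;
\item the intersection of two slabs of width $T^{1/2+3\eta}$, with distinct indices;
\item the intersection of $k_0$ slabs of width $T^{1-\theta_0}$, with distinct indices.
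\end{enumerate}
Let $F_i',F_i'',F_i'''$ be the cutoffs at $b_iT$ of widths $T^{1-\theta_0}$, $T^{1/2+3\eta}$ and $T^{2\eta}$. By (1), we may replace each indicator function by
\[
F_i'''=F_i'+(F_i''-F_i')+(F_i'''-F_i'').
\]
Expand the product. Terms with two factors of the third kind are controlled by (2). Terms with $k_0$ factors not of the first kind are controlled by (3). The same bounds hold for $J$ by \eqref{eq:J}, and the claim covers all remaining terms. Hence the error is $O(T^{d-1+6\eta})$.

If $\cQ$ contains a nilpotent matrix, transversality gives $\fc_\cQ>0$. The count can change only when $b_iT\in\Z$ for some $b_i\ne0$. It is therefore constant on arbitrarily distant intervals of length $\gg1$, on which $\fc_\cQ T^d$ varies by $\gg T^{d-1}$. \qed

\appendix
\section{Computations in Sections \ref{sec:linear} and \ref{sec:main}}\label{app}
\subsection{Proof of Lemma \ref{lem:alg}}\label{app:alg}
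Suppose that $E_1^{2\lambda}$ maps degree $-\lambda$ bijectively onto degree $\lambda$ for every $\lambda\ge0$. Then every graded $E_1$-invariant subspace has nonnegative weight. By $\mathfrak{sl}_2$-theory, this applies to $\fg$ and to $(\fg/\fu)[\frac12]$. Also, the $e$-invariant subspace of $\CC^n$ of dimension $k$ has weight $k(n-k)/2$. This proves (1) and (2) when $1\in S$.

For (3), note that $j\in S$. The space $\CC^n$ splits into strings for $e'^j$, whose central degrees have absolute value less than $j/2$. So $h'=jh''+z$, where $(e'^j,2h'')$ extends to an $\mathfrak{sl}_2$-triple commuting with $z$, and the eigenvalues of $\ad z$ lie in $(-j,j)$. Replace $W$ by its associated graded space for $\ad z$. Its $h''$-weight is nonnegative by the first paragraph. Its $z$-weight is at least $-j\codim W$, because $\tr\ad z=0$. This proves (3).

It remains to prove (1) and (2) when $1\notin S$. Put $\eps=\sqrt{2c_0}$. Then $\eps n>1$, and $S$ omits at most $\eps n$ indices. Implied constants are now absolute, and $\eps$ is sufficiently small. Let $W\subset\fg\otimes\CC$ be graded and invariant under $\ad e^j$ for $j\in S$.

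\medskip\noindent\emph{Step 1: leading monomials.}
Identify $M_n(\CC)$ with $\CC[x,y]/(x^n,y^n)$ by sending $e^aE_{n,1}e^b$ to $x^ay^b$. This element has degree $a+b-n+1$ in the module, and $\ad e^j$ becomes multiplication by $p_j=x^j-y^j$. Let $\Pi$ be the semigroup of leading exponents, for the order by the power of $x$, of the homogeneous elements of $\CC[p_j\mid j\in S]\subset\CC[x,y]$.

For $k<n$, the products $p_ap_{k-a}$ with $a<k/2$ and $a,k-a\in S$ give $k/2-O(\eps n)$ independent symmetric polynomials of degree $k$. Multiplying such products by $p_{\min S}$ gives $k/2-O(\eps n)$ independent antisymmetric polynomials of degree $k$. So $\Pi$ omits $O(\eps n)$ exponents of each degree $k<n$.

Suppose that $a+b<n$ and $a,b\ge C\eps n$. The $(a+1)(b+1)$ ways to write $(a,b)$ as a sum of two exponents cannot all involve an omitted one, so $(a,b)\in\Pi$. Sums of three such exponents show that $\Pi\supset[\nu,n-1]^2$ for an integer $\nu=O(\eps n)$.

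Let $\Sigma\subset[0,n-1]^2$ be the set of leading exponents of $W$, and let $\Sigma'$ be its upward closure in this square. Every point of $\Sigma'+(\nu,\nu)$ in the square lies in $\Sigma$. Hence $|\Sigma'\setminus\Sigma|=O(\eps n^2)$.

Call a pair of points \emph{mixed} if exactly one of them is in $\Sigma'$. Twice the weight of $\Sigma'$ equals the number of mixed pairs in a common row or column. Join an arbitrary mixed pair by a row and then a column. One of the two moves is a mixed pair, and each such move arises at most $n$ times. Therefore
\begin{equation}\label{eq:upset}
\wt W\ge\frac{\dim W\,(n^2-\dim W)}{2n}-O(\eps n^3).
\end{equation}
Call $W$ \emph{small} if $\dim W<n^2/100$. If the degree $-l$ occurs in $W$, then $|\Sigma'|\ge ln$. So a small $W$ has no degree below $-n/50$.

\medskip\noindent\emph{Step 2: small subspaces.}
We show that a small $W$ satisfies
\begin{equation}\label{eq:small}
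\wt W\ge\tfrac12\dim W,\qquad\text{and}\qquad\wt W\ge d\ \text{ if }W\supset\fu.
\end{equation}
Let $Y=\sum Y_iE_{i,i-l}$ be traceless, where $0\le l\le n/50$. Extend $(Y_i)$ by zeros to $1\le i\le n+l$. For $n/10\le j\le n/5$, the entries of $[e^j,Y]$ are the differences $Y_{i+j}-Y_i$. If $[e^j,Y]$ and $[e^{j+1},Y]$ both lie in $\fu$, then $(Y_i)$ is an arithmetic progression. For $l>0$ it vanishes at both ends, so $Y=0$. If both commutators vanish, then $(Y_i)$ is constant, and $Y=0$ also for $l=0$.

The set $S\cap[n/10,n/5]$ contains at least $n/30$ disjoint pairs $\{j,j+1\}$. Let $M$ be the largest dimension of a graded piece of $W$ of degree $\le0$. By the injectivity just proved, $W$ has dimension at least $Mn/30$ in the degrees above $n/20+1$. Hence
\[
\wt W-\tfrac12\dim W\ge Mn^2/600-M(n/50+1)^2\ge0.
\]
If $W\supset\fu$, apply the same argument to $W/\fu$, with $M$ taken over the negative degrees. It gives $\wt(W/\fu)\ge0$. Since $\wt\fu=d$, this proves \eqref{eq:small}.

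\medskip\noindent\emph{Step 3: conclusion.}
The orthogonal complement $W^\perp$ for the trace form is graded and invariant, and $\wt W^\perp=\wt W$. If neither space is small, then \eqref{eq:upset} gives $\wt W\ge n^2$. Together with \eqref{eq:small} for $W$ or for $W^\perp$, this shows that $\wt W\ge0$ always, and that $\wt W\ge\frac12\codim W$ when $W\supset\fu$. Since $\dim\fg/\fu=2d$, these are the two assertions of (1).

For (2), let $W_0\subset\CC^n$ be graded and invariant, of dimension $k$. Then $W=\mathrm{Hom}(\CC^n/W_0,W_0)$ is invariant, of dimension $k(n-k)\le n^2/4$ and of weight $n\wt W_0$. By \eqref{eq:upset} or \eqref{eq:small}, $\wt W\ge\frac12\dim W$. \qed

\subsection{Proof of Lemma \ref{lem:decay}}\label{app:decay}
Part (1) is a form of Oh's bound \cite{Oh}, and we recall the argument. Consider the $k$ commuting copies of $\mathrm{SL}_2(\R)$ acting on the coordinates $\{i,n+1-i\}$, for $i\le k$. Each lies in a subgroup $\mathrm{SL}_2(\R)\ltimes\R^2$, and $\R^2$ has no invariant vectors. So $\pi$ is tempered on each copy \cite[Chapter V]{HT}, and hence on their product. By \cite{CHH}, unit eigenvectors $\varphi_1,\varphi_2$ of $\mathrm{SO}(2)^k$ satisfy
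\[
\langle\pi(\mathrm{diag}(\lambda_i))\varphi_1,\varphi_2\rangle\ll\prod_{i\le k}(\lambda_i/\lambda_{n+1-i})^{-1/4}\le(\lambda_1\cdots\lambda_k)^{-1/4}.
\]
Here the part of the diagonal matrix that centralizes the $k$ copies has been absorbed in $\varphi_1$. For any rotation of $\varphi$, the norms of its $\mathrm{SO}(2)^k$-eigencomponents sum to $O(R^k)$. The Cartan decomposition now gives (1).

For (2), identify $\R^n$ with $\R[x]/(x^n)$, on which $e$ acts as $x$. Up to a matrix of norm $O(2^{nq-t})=O(1)$, the element $u_t(2^q*\omega)$ is multiplication by
\[
p=\exp\sum_j2^{jq}\omega_jx^j=1+\sum_j2^{jq}\tilde\omega_jx^j.
\]
The map $\omega\mapsto\tilde\omega$ preserves volume and does not depend on $q$. Let $k=\lfloor n/20\rfloor+1$. If $\lambda_k\ge2^{nq/20}$, then (1) bounds the integrand by $O(R^n2^{-n^2q/1600})$.

Otherwise some unit vector $v$ of degree less than $k$ satisfies $|pv|\ll2^{nq/20}$. We may take $v$ in a $2^{-nq}$-net, which has $O(2^{n^2q/20})$ elements. Fix $v$. There are at least $n/4$ indices $j$ with $n/2\le j\le n-k$. On the span of the corresponding $x^j$, multiplication by $v$ involves no truncation, so it is injective with singular values $\gg1$. Given the other coefficients of $p$, these coefficients are thus confined to a ball of radius $O(2^{nq/20})$. The exceptional $\omega$ therefore have measure
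\[
\ll2^{n^2q/20}\big(2^{nq/20-nq/2}\big)^{n/4}=2^{-n^2q/16}.
\]
This proves (2). \qed

\end{document}
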